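# The wavefront set conjectures for classical $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the wavefront upper bound conjecture of Ciubotaru–Kim and Hazeltine–Liu–Lo–Shahidi for all irreducible representations of symplectic, special orthogonal and unitary groups over any $p$-adic field. For the quasi-split groups we prove Jiang's conjecture on local Arthur packets, including sharpness of the bound. There is no restriction on $p$. The main step is a branching theorem: under restriction or Bessel descent, the monodromy of the Aubert dual loses at most one column, in the sense of dominance.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ and $\pi$ an irreducible representation of a reductive group over $F$. Near the identity, the character of $\pi$ has an expansion
$$\Theta_\pi(\exp X)=\sum_{\mathcal O}c_{\mathcal O}(\pi)\,\hat\mu_{\mathcal O}(X)$$
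over nilpotent orbits [HC]. The geometric wavefront set $\mathrm{WF}(\pi)$ consists of the maximal geometric orbits that occur.

Write $\hat\pi$ for the Aubert dual of $\pi$ and $d$ for Spaltenstein duality. Write $\mathfrak p(\phi)$ for the nilpotent orbit given by the $\mathrm{SL}_2$ of an $L$-parameter $\phi$, and $\mathfrak p(\psi)$ for the orbit given by the Arthur $\mathrm{SL}_2$ of an Arthur parameter $\psi$.

Ciubotaru, Mason-Brown and Okada [CMO] proved that $\mathrm{WF}(\pi)=\{d(\mathfrak p(\phi_{\hat\pi}))\}$ when $\pi$ is unipotent with real infinitesimal character and $p$ is large. They also showed that this equality fails in general. The following statements are expected to hold always.

**Conjecture 1** ([CK], [HLLS]). Every orbit in $\mathrm{WF}(\pi)$ is $\le d(\mathfrak p(\phi_{\hat\pi}))$.

**Conjecture 2** (Jiang [Ji]; see [LS]). Let the group be quasi-split and let $\Pi_\psi$ be an Arthur packet. For $\pi\in\Pi_\psi$, every orbit in $\mathrm{WF}(\pi)$ is $\le d(\mathfrak p(\psi))$. Moreover $\mathrm{WF}(\pi)=\{d(\mathfrak p(\psi))\}$ for some $\pi\in\Pi_\psi$.

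For tempered $\psi$, Conjecture 2 is Shahidi's generic packet conjecture.

**Previous results.** Besides [CMO], Conjecture 1 is known for:

- $\mathrm{GL}_n$ [MW1];
- anti-tempered unipotent representations of $\mathrm{SO}_{2n+1}$ [Wa2];
- $G_2$, and depth-zero supercuspidals of classical groups [CK];
- generic representations of classical groups (see [Lo]).

Partial results on Conjecture 2 are in [LS], and its upper bound for real groups is proved in [AIMV].

The strongest $p$-adic result is due to Atobe and Ciubotaru [AC]. It concerns split symplectic and orthogonal groups of rank $n$ with $p>6n$ ($p>6n+3$ in type $B$). They show that $d(\mathfrak p(\psi))$ occurs in $\Pi_\psi$ and that all other orbits have smaller dimension. They deduce both conjectures in this range from a hypothesis on twisted transfer. The account in [Lo] credits them with Conjecture 1 for split $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$ when $p\gg0$.

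**New results.** Let $V$ be a nondegenerate symplectic or quadratic space over $E=F$, or a hermitian space over a quadratic extension $E/F$. Let $G(V)$ be the identity component of its isometry group. As in [Ar], for even orthogonal groups we identify representations, parameters and orbits that are conjugate under the full orthogonal group.

**Theorem A.** *Conjecture 1 holds for every irreducible representation of every $G(V)$, for every $p$.*

**Theorem B.** *Conjecture 2 holds for every quasi-split $G(V)$, for every $p$.*

In particular $p=2$ and wildly ramified groups are allowed, and Theorem A includes the non-quasi-split $G(V)$. We do not treat exceptional groups or quaternionic forms.

**Method.** We remove the rows of a nilpotent orbit one at a time by Bessel descent, in the spirit of [GRS] and [JLZ]. The new ingredient is Theorem C in §4, which controls the parameters of *all* irreducible subquotients of a descent. It is an inequality of the kind suggested by the non-tempered Gan–Gross–Prasad conjecture [GGP2]. No transfer of nilpotent orbital integrals is computed, which is why $p$ is arbitrary.

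## 2. Notation and quoted results

### 2.1. Partitions

For a partition $\lambda$ put
$$s_k(\lambda)=\lambda_1+\dots+\lambda_k,\qquad r_k(\lambda)=|\lambda|-s_k(\lambda).$$
View a parameter $\phi$ of $G(V)$ as an $N$-dimensional representation of $W_E\times\mathrm{SL}_2$. Let $S_b$ be the irreducible $b$-dimensional representation of $\mathrm{SL}_2$, with $S_b=0$ for $b\le0$. If $\mathfrak p(\phi)=(b_1,b_2,\dots)$, put
$$R_k(\phi)=\sum_i\max(b_i-k,0)=N-s_k(\mathfrak p(\phi)^t).$$

Let $\varepsilon=1$ for odd orthogonal groups and $\varepsilon=0$ otherwise. The standard formulas for $d$ (see [CMO]) say that the Jordan type $\lambda$ of an orbit of $G(V)$ satisfies $\lambda\le d(\mathfrak p(\phi))$ if and only if, for all $k$,
$$s_k(\lambda)\le N-R_k(\phi)+\varepsilon.\tag{1}$$
For orthogonal and unitary groups $\dim V=N+\varepsilon$, so (1) reads $r_k(\lambda)\ge R_k(\phi)$.

### 2.2. Representations

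We write $\pi\le M$ if $\pi$ is an irreducible subquotient of $M$. Induction ($\times$, $\rtimes$) and Jacquet functors are normalized. The functor $\mathrm{Jac}_\ell$, for $\ell\ge0$, goes to a Levi subgroup $\mathrm{GL}_\ell(E)\times G(V_0)$, and $\mathrm{Jac}$ means $\mathrm{Jac}_\ell$ for some $\ell$. Split $\mathrm{SO}_2$ is regarded as $\mathrm{GL}_1\times\mathrm{SO}_0$, with no supercuspidal or discrete series representations.

Put $\nu=|\det|_E$. The letter $\rho$ denotes a unitary supercuspidal representation of some $\mathrm{GL}_{d_\rho}(E)$, or its parameter. A *segment* is a set $[x,y]=\{x,x+1,\dots,y\}$, possibly empty, with *centre* $(x+y)/2$. Let $\mathrm{St}_\rho[x,y]$ be the essentially square-integrable representation with cuspidal support $\rho\nu^x,\dots,\rho\nu^y$. Its Aubert dual is generic only if the segment has at most one element.

For an irreducible representation $\tau$ of $\mathrm{GL}_\ell(E)$, let $e(\tau)$ be the multiset of real numbers to which each $\rho\nu^x$ in the cuspidal support contributes $d_\rho$ copies of $x$. Define $e(\phi)$ likewise: a summand $\rho\nu^x\boxtimes S_b$ contributes $d_\rho$ copies of the segment of length $b$ and centre $x$. We write $\sqcup$ for the sum of multisets, and $\pm A=A\sqcup(-A)$.

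Aubert duality [Au] preserves cuspidal support and commutes with induction in the Grothendieck group. If $\tau^*$ denotes the conjugate dual of $\hat\tau$, then
$$\tau\otimes\pi_0\le\mathrm{Jac}\,\pi\iff\tau^*\otimes\hat\pi_0\le\mathrm{Jac}\,\hat\pi,\qquad e(\tau^*)=-e(\tau).\tag{2}$$
By Casselman's criterion, $\pi$ is a discrete series if and only if $e(\tau)$ has positive sum whenever $\tau\otimes\pi_0\le\mathrm{Jac}_\ell\,\pi$ with $\ell>0$.

We use the local Langlands correspondence of [Ar], [Mok], [Mœ], [MR]. The inputs left open in [Ar] are supplied by [AGIKMS] and [HD]. We need the following properties ([Mœ], [MT], [MR], [Xu1]).

**(L1)** Each irreducible $\pi$ is a subquotient of some $I=\mathrm{St}_1\times\dots\times\mathrm{St}_r\rtimes\delta$, with $\delta$ a discrete series, such that $\phi_\pi$ is the sum of $\phi_\delta$, the $\phi_{\mathrm{St}_i}$ and their conjugate duals. If $\tau\otimes\pi_0\le\mathrm{Jac}\,\pi$, then $e(\phi_\pi)=\pm e(\tau)\sqcup e(\phi_{\pi_0})$.

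**(L2)** Let $\sigma$ be supercuspidal. There is at most one $\alpha>0$ for which $\rho\nu^\alpha\rtimes\sigma$ reduces. Call it $\alpha_\rho(\sigma)$, and put $\alpha_\rho(\sigma)=0$ if there is none. Then $\alpha_\rho\in\frac12\mathbb Z$ and
$$\phi_\sigma=\bigoplus_\rho\rho\boxtimes(S_{2\alpha_\rho-1}\oplus S_{2\alpha_\rho-3}\oplus\cdots).$$
If $\alpha=\alpha_\rho>0$, then $\rho$ is conjugate self-dual, and $\rho\nu^\alpha\rtimes\sigma$ has two constituents $\sigma_\rho^\pm$. Their Jacquet modules are $\rho\nu^{\pm\alpha}\otimes\sigma$, and Aubert duality exchanges them.

**(L3)** Call an irreducible representation *strongly positive* if all exponents in its cuspidal Jacquet modules are positive. Each discrete series $\delta$ satisfies
$$\delta\le\prod_i\mathrm{St}_{\rho_i}[-y_i,x_i]\rtimes\delta_+,\qquad \phi_\delta=\bigoplus_i\rho_i\boxtimes(S_{2x_i+1}\oplus S_{2y_i+1})\oplus\phi_{\delta_+},$$
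with $x_i>y_i\ge0$ in $\frac12\mathbb Z$ and $\delta_+$ strongly positive. Each strongly positive $\delta_+$ satisfies
$$\delta_+\le\prod_\rho\prod_{i=1}^{\lceil\alpha_\rho\rceil}\mathrm{St}_\rho[\alpha_\rho-i+1,z_{\rho,i}]\rtimes\sigma,\qquad\phi_{\delta_+}=\bigoplus_{\rho,i}\rho\boxtimes S_{2z_{\rho,i}+1}.$$
Here $\sigma$ is supercuspidal, $\alpha_\rho=\alpha_\rho(\sigma)$, $z_{\rho,i}\in\alpha_\rho-i+\mathbb Z_{\ge0}$ and $z_{\rho,1}>z_{\rho,2}>\cdots$.

### 2.3. Whittaker and Bessel models

Fix a nontrivial character $\psi_F$ of $F$ and the trace form on $\mathfrak g$. A nilpotent element $f$ lies in an $\mathfrak{sl}_2$-triple, which grades $\mathfrak g$ with $f\in\mathfrak g_{-2}$. For a smooth representation $M$, let $\mathrm{Wh}_f(M)$ be its coinvariants under $\exp\mathfrak g_{\ge2}$, twisted by $\exp X\mapsto\psi_F(\langle f,X\rangle)$. This functor is exact. Let $\mathcal N(M)$ be the set of Jordan types of those $f$ with $\mathrm{Wh}_f(M)\ne0$.

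**(W1)** ([MW1]; [Va] for $p=2$.) For irreducible $\pi$, the maximal elements of $\mathcal N(\pi)$ form $\mathrm{WF}(\pi)$.

**(W2)** ([MW1, II.1–2].) The maximal elements of $\mathcal N(\tau\rtimes\pi_0)$ are the maximal orbits among those induced from $\lambda_\tau\in\mathrm{WF}(\tau)$ and $\lambda_0\in\mathrm{WF}(\pi_0)$. The induced orbit is the collapse of $2\lambda_\tau+\lambda_0$. For a segment of length $b$, the Aubert dual of $\mathrm{St}_\rho[x,y]$ has wavefront set $(d_\rho,\dots,d_\rho)$, with $b$ parts.

Now let $V$ be quadratic or hermitian. Suppose $V=V'\oplus Ev\oplus\mathbb H^j$, where $\mathbb H$ is the hyperbolic plane. Let $f$ be regular nilpotent on $Ev\oplus\mathbb H^j$ and zero on $V'$. The *Bessel descent* is $D_jM=\mathrm{Wh}_f(M)$, viewed as a representation of $G(V')$. Thus $D_0$ is restriction. Within each argument the value $\langle v,v\rangle$ is fixed.

Put $m(\pi,\pi')=\dim\mathrm{Hom}(D_j\pi,\pi')$. If $\pi$ belongs to a member of the Witt tower of $V$ that is smaller than $V'$, then $m$ is defined as usual by exchanging the roles of the two groups.

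**(B)** For irreducible representations, $m(\pi,\pi')\le1$ ([AGRS], [Wa1], [GGP1]). If $\pi,\pi'$ are tempered and the $\mathrm{St}_i$ have centres $c_1\ge\dots\ge c_r\ge0$, then
$$m(\mathrm{St}_1\times\dots\times\mathrm{St}_r\rtimes\pi,\pi')=m(\pi,\pi')$$
([MW2, Prop. 1.3], [GI, §9]).

## 3. Three general lemmas

In §§3–4, $V$ is quadratic or hermitian. Descents need not have finite length, so we first record two consequences of the theory of the Bernstein centre [BD].

**Lemma 1.** *Let $M$ be a smooth representation of a reductive $p$-adic group.*

(a) *If $\mathrm{Wh}_f(M)\ne0$, then $\mathrm{Wh}_f(\pi)\neq0$ for some $\pi\le M$.*

(b) *If a Jacquet module of $M$ has a supercuspidal irreducible subquotient $x$, then some $\pi\le M$ has cuspidal support $x$.*

*Proof.* We may assume that $M$ is finitely generated. It is then noetherian and of countable dimension.

(a) Passing to a quotient, assume that $\mathrm{Wh}_f$ kills every proper quotient of $M$. Let $z$ be an element of the Bernstein centre with $zM\ne0$. Then $\mathrm{Wh}_f(M/zM)=0$, so $\mathrm{Wh}_f(zM)\ne0$. Since $zM$ is a quotient of $M$, the element $z$ is injective on $M$. Hence $z$ is invertible on $\mathrm{Wh}_f(M)$.

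An operator on a nonzero complex space of countable dimension has nonempty spectrum. So the centre acts on $M$ by scalars. Then $M$ has finite length, and (a) follows by exactness.

(b) Let $\mathfrak m$ be the maximal ideal of the centre defined by $x$. If $M=\mathfrak mM$, then by Nakayama's lemma some element of $1+\mathfrak m$ kills $M$. It then kills the Jacquet modules of $M$, which is absurd. Take $\pi\le M/\mathfrak mM$. ∎

The next lemma is a root exchange as in [GRS]. We prove it by deforming the grading, following [GGS].

**Lemma 2.** *If $\lambda\in\mathcal N(M)$ and $\lambda_1=2j+1$, then $(\lambda_2,\lambda_3,\dots)\in\mathcal N(D_jM)$ for a suitable $v$.*

*Proof.* Let $f$ have type $\lambda$ and $\mathrm{Wh}_f(M)\ne0$. Split off one nondegenerate Jordan block of size $2j+1$. This gives $V=V''\oplus V'$, $f=f''+f'$ and $\mathfrak g=\mathfrak g''\oplus\mathfrak g'\oplus\mathfrak q$. The two $\mathfrak{sl}_2$-triples bigrade $\mathfrak q\cong\mathrm{Hom}(V',V'')$ as $\bigoplus\mathfrak q_{a,b}$, with $a$ even and $|a|,|b|\le2j$. For $0<t\le1$ put
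$$\mathfrak n_t=\mathfrak g''_{\ge2}\oplus\mathfrak g'_{\ge2}\oplus\bigoplus_{a+tb>1}\mathfrak q_{a,b},\qquad\mathfrak w_t=\bigoplus_{a+tb=1}\mathfrak q_{a,b}.$$
Comparing weights shows that $\mathfrak n_t$ is an ideal of the nilpotent algebra $\mathfrak n_t\oplus\mathfrak w_t$ with abelian quotient. It also shows that $\langle f,\cdot\rangle$ vanishes on $[\mathfrak n_t,\mathfrak n_t\oplus\mathfrak w_t]$. Let $M_t$ be the twisted coinvariants of $M$ under $\exp\mathfrak n_t$. Then $M_1=\mathrm{Wh}_f(M)$, and $M_t=\mathrm{Wh}_{f'}(D_jM)$ for small $t$.

The form $\langle f,[\cdot,\cdot]\rangle$ on $\mathfrak w_t$ is nondegenerate. For $t=1$ this is $\mathfrak{sl}_2$-theory. For $t<1$ only $f''$ contributes. The kernel of $\mathrm{ad}f''$ on $\mathfrak q$ has $a=-2j$, hence $a+tb\le0$, so it meets $\mathfrak w_t$ trivially.

Decreasing $t$ slightly adds to $\mathfrak n_t$ the part of $\mathfrak w_t$ with $b<0$. If $t<1$, increasing $t$ slightly adds the part with $b>0$. In each case the added subspace is isotropic. By the Stone–von Neumann theorem, the vanishing of $M_t$ is therefore independent of $t$. ∎

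Write $V=V^\flat\oplus Ev$, and let $\Gamma_j$ be the Gelfand–Graev representation of $\mathrm{GL}_j(E)$. The following is a local form of the tower property of [GRS].

**Lemma 3.** *Let $\Pi$ be a representation of $G(V)$ of finite length. Then $\mathrm{Jac}_\ell(\Pi|_{G(V^\flat)})$ has a finite filtration with graded pieces*
$$(\tau\nu^{1/2}\times\Gamma_j)\otimes D_j\pi_0,$$
*where $0\le j\le\ell$ and $\tau\otimes\pi_0$ runs over the composition factors of $\mathrm{Jac}_{\ell-j}\Pi$.*

*Proof.* Let $X\subset V^\flat$ be totally isotropic of dimension $\ell$. Let $U^\flat\subset U$ be the unipotent radicals of its stabilizers in $G(V^\flat)$ and $G(V)$. Then $U^\flat$ is normal in $U$ and $U/U^\flat\cong X$. So the mirabolic group $\mathrm{GL}(X)\ltimes X$ acts on the coinvariants $\Pi_{U^\flat}$.

Restrict the Bernstein–Zelevinsky filtration [BZ] of this module to $\mathrm{GL}(X)$. Its pieces are $\nu^{1/2}(\Pi_{U^\flat})^{(j+1)}\times\Gamma_j$. The unipotent group and character defining the $(j+1)$-st derivative are exactly those defining $D_j\circ\mathrm{Jac}_{\ell-j}$.

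It remains to compute the twist. Put $n=\dim V-1$ in the orthogonal case and $n=\dim V$ in the unitary case. Undoing the normalization of $\mathrm{Jac}_{\ell-j}$, and applying those of the derivative, the restriction and $\mathrm{Jac}_\ell$, twists $\tau$ by $\nu$ to the power
$$\tfrac{n-\ell+j}2-\tfrac{j+1}2+\tfrac12-\tfrac{n-1-\ell}2=\tfrac12 .\qquad∎$$

Say that a pair $(B,\kappa)$ *occurs* if some Jacquet module of $\Pi|_{G(V^\flat)}$ has an irreducible subquotient $\tau_1\otimes\dots\otimes\tau_r\otimes\kappa$ with $\bigsqcup e(\tau_i)=B$. Let $\chi_j$ be a supercuspidal representation of $\mathrm{GL}_j(E)$ with exponent $\frac13$. It is a quotient of $\Gamma_j$. Lemma 3, the geometric lemma and transitivity of Jacquet functors give three rules.

* **(T1)** If $(B,\kappa)$ occurs, there are $\tau\otimes\pi_0\le\mathrm{Jac}\,\Pi$ and $j$ such that $e(\tau)+\frac12\subset B$ and $\kappa\le D_j\pi_0$.
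* **(T2)** If $\tau\otimes\pi_0\le\mathrm{Jac}\,\Pi$ and $\kappa\le D_j\pi_0$, then $\chi_j\otimes\tau\nu^{1/2}\otimes\kappa$ is a subquotient of a Jacquet module of $\Pi|_{G(V^\flat)}$.
* **(T3)** If $(B,\kappa)$ occurs and $\tau\otimes\kappa_0\le\mathrm{Jac}\,\kappa$, then $(B\sqcup e(\tau),\kappa_0)$ occurs.

## 4. The branching theorem

**Theorem C.** *Let $\delta$ be a discrete series of an orthogonal or unitary group, with parameter $\phi$. Let $\Pi$ be $\hat\delta$ or $|\cdot|_E^{1/4}\rtimes\hat\delta$. If $\pi'\le D_j\Pi$ for some $j\ge0$, then*
$$R_{k-1}(\phi_{\hat\pi'})\ge R_k(\phi)\qquad\text{for all }k\ge1.$$

We first study the supercuspidal constituents of descents. Fix a supercuspidal representation $\sigma'$ of a group in the Witt tower of $V^\flat$. Let $w(\tau)$ be the dimension of the space of Whittaker functionals on $\tau$.

**Lemma 4.** *There is an additive function $\mathbf m\ge0$ on finite-length representations of the groups in the Witt tower of $V$ with the following properties.*

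1. $\mathbf m(\tau\rtimes\pi)=w(\tau)\,\mathbf m(\pi)$.
2. *If $\pi$ lives on a larger space than $\sigma'$, then $\mathbf m(\pi)$ is the multiplicity of $\sigma'$ in the appropriate $D_j\pi$.*
3. *$\mathbf m(\sigma)\in\{0,1\}$ for supercuspidal $\sigma$.*

*Proof.* Set $\mathbf m=m(\cdot,\sigma')$ on standard modules and extend linearly. Property 3 is part of (B).

Products of representations $\mathrm{St}_i$ span the Grothendieck groups of the general linear groups, and each has $w=1$. In the Grothendieck group of $G(V)$ such factors may be permuted and replaced by their conjugate duals. Factors of centre $0$ produce direct sums of standard modules. So property 1 follows from (B).

The functor $D_j$ is exact and $\sigma'$ is injective. Hence $m(\cdot,\sigma')$ is additive on the larger groups, which gives property 2.

Finally, $\mathbf m(\pi)=\mathbf m(\chi\rtimes\pi)\ge0$ for a supercuspidal $\chi$ of large rank. ∎

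**Lemma 5.** *Let $\sigma$ be supercuspidal with $\mathbf m(\sigma)=1$. Put $\alpha=\alpha_\rho(\sigma)$ and $\alpha'=\alpha_\rho(\sigma')$, and suppose $\alpha>0$. If $\mathbf m(\sigma_\rho^-)\ne0$, then $\alpha'=\alpha+\frac12$. If $\mathbf m(\sigma^-_\rho)=0$ and $\alpha>\frac12$, then $\alpha'=\alpha-\frac12$.*

*Proof.* By Lemma 4, $\mathbf m(\sigma_\rho^+)+\mathbf m(\sigma_\rho^-)=1$. Choose the sign with $\mathbf m(\sigma^\pm_\rho)=0$ and put $s=\pm\alpha+\frac12$. We must show that $\rho\nu^s\rtimes\sigma'$ is reducible if $s\ne0$.

Apply (T1)–(T3) to $\Pi_1=\chi\rtimes\sigma_\rho^\pm$, where $\chi$ is supercuspidal of large rank with exponent $\frac14$. Up to semisimplification, a Jacquet module of $\Pi_1$ contains $\rho\nu^{\pm\alpha}\otimes(\chi\rtimes\sigma)$, and $\mathbf m(\chi\rtimes\sigma)=1$. By (T2), $\chi_j\otimes\rho\nu^s\otimes\sigma'$ appears in a Jacquet module of the restriction of $\Pi_1$. Apply Lemma 1(b) to $\mathrm{Jac}_j$ of that restriction. It shows that $(e(\chi_j),\kappa)$ occurs for some $\kappa\le\rho\nu^s\rtimes\sigma'$.

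Suppose $\rho\nu^s\rtimes\sigma'$ is irreducible. By (T3), a pair $(B,\sigma')$ then occurs in which every entry of $B$ is $\frac13$ or $-s$. On the other hand, for $\tau\otimes\pi_0\le\mathrm{Jac}\,\Pi_1$, every entry of $e(\tau)+\frac12$ is $\frac14$, $\frac34$ or $s$. So (T1) holds with $e(\tau)$ empty. This gives $\mathbf m(\sigma_\rho^\pm)=\mathbf m(\Pi_1)\ne0$, a contradiction. ∎

For a tempered parameter $\phi=\bigoplus\rho_i\boxtimes S_{b_i}$, put $\phi^-=\bigoplus\rho_i\boxtimes S_{b_i-1}$.

**Lemma 6.** *If $\delta_0$ is strongly positive and $\mathbf m(\hat\delta_0)\ne0$, then $\phi_{\delta_0}^-\subset\phi_{\sigma'}$.*

*Proof.* Use (L3) for $\delta_0$ and apply Aubert duality. Lemma 4 gives $\mathbf m(\sigma)=1$, and shows that each segment has at most one element. Thus $z_{\rho,i}\le\alpha_\rho-i+1$.

Fix $\rho$ with $\alpha=\alpha_\rho>0$. The $\rho$-part of $\phi_{\delta_0}^-$ is $\bigoplus_i\rho\boxtimes S_{2z_{\rho,i}}$. The integers $2z_{\rho,i}$ are distinct and congruent to $2\alpha$ modulo $2$.

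Suppose $z_{\rho,1}=\alpha-1$. Then these integers are at most $2\alpha-2$. If $\alpha=\frac12$ there is nothing to prove. Otherwise Lemma 5 gives $2\alpha'-1\in\{2\alpha-2,2\alpha\}$, and (L2) gives the inclusion.

Suppose $z_{\rho,1}=\alpha$. Then $\delta_0\le\tau\times\rho\nu^\alpha\rtimes\sigma$, where the cuspidal support of $\tau$ does not contain $\rho\nu^{\pm\alpha}$. Every cuspidal Jacquet constituent of $\tau\rtimes\sigma^-_\rho$ involves $\rho\nu^{-\alpha}$. Strong positivity therefore forces $\delta_0\le\tau\rtimes\sigma_\rho^+$. Dualizing, we get $\mathbf m(\sigma_\rho^-)\ne0$. So $2\alpha'-1=2\alpha$ by Lemma 5, and (L2) again gives the inclusion. ∎

Now let $\Pi$ and $\phi$ be as in Theorem C. For $\tau\otimes\pi_0\le\mathrm{Jac}\,\Pi$, let $A(\tau)$ be the part of the multiset $-e(\tau)-\frac12$ that lies in $\frac12\mathbb Z$.

**Lemma 7.** (a) *$A(\tau)$ is a sum of segments with centres $\ge0$.*

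(b) *If $\mathbf m(\pi_0)\ne0$, then $e(\phi^-)\subset\pm A(\tau)\sqcup e(\phi_{\sigma'})$.*

*Proof.* A factor $|\cdot|^{\pm1/4}$ in $\tau$ does not affect $A(\tau)$, and such a factor in $\pi_0$ does not affect $\mathbf m$. By the geometric lemma we may therefore assume $\Pi=\hat\delta$. By (2), $\tau^*\otimes\hat\pi_0\le\mathrm{Jac}\,\delta$ and $A(\tau)=e(\tau^*)-\frac12$.

(a) By the Langlands classification, $\tau^*$ embeds in a product $\mathrm{St}_1\times\dots\times\mathrm{St}_r$ with nondecreasing centres. The first centre is positive by Casselman's criterion. All the centres lie in $\frac12\mathbb Z$, so they are all at least $\frac12$.

(b) Use (L3) and Tadić's form of the geometric lemma [Ta]. There are a constituent $\tau_+\otimes\delta_0\le\mathrm{Jac}\,\delta_+$ and numbers $u_i,v_i$ with $-y_i\le1-v_i\le u_i\le x_i+1$ such that
$$\tau^*\le\prod_i\big(\mathrm{St}_{\rho_i}[u_i,x_i]\times\mathrm{St}_{\rho_i}[v_i,y_i]\big)\times\tau_+,\qquad\hat\pi_0\le\prod_i\mathrm{St}_{\rho_i}[1-v_i,u_i-1]\rtimes\delta_0.$$
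Since $\mathbf m(\pi_0)\ne0$, Lemma 4 gives $u_i+v_i\le2$ and $\mathbf m(\hat\delta_0)\ne0$. The first condition implies
$$e(S_{2x_i}\oplus S_{2y_i})=\pm[\tfrac12-y_i,x_i-\tfrac12]\ \subset\ \pm[u_i-\tfrac12,x_i-\tfrac12]\sqcup\pm[v_i-\tfrac12,y_i-\tfrac12].$$

The representation $\delta_0$ is strongly positive, with the same $\sigma$ as $\delta_+$. Let $z^0_{\rho,i}$ be its numbers in (L3). All exponents of $\tau_+$ are positive. Comparing cuspidal supports therefore shows that $z^0_{\rho,i}\le z_{\rho,i}$, and that the support of $\tau_+$ is the sum of the $\rho$-segments $[z^0_{\rho,i}+1,z_{\rho,i}]$. Hence
$$e(\phi^-_{\delta_+})\subset\pm\big(e(\tau_+)-\tfrac12\big)\sqcup e(\phi^-_{\delta_0}).$$
Add these inclusions, taking the $i$-th one $d_{\rho_i}$ times, and apply Lemma 6. ∎

**Proof of Theorem C.** By the Langlands classification, $\hat\pi'$ embeds in $\mathrm{St}_1\times\dots\times\mathrm{St}_r\rtimes\kappa$, with $\kappa$ tempered and all centres negative. Put $B=\bigsqcup e(\mathrm{St}_i)$. By (T2), (2) and (T3), the pair $(e(\chi_j)\sqcup(-B),\hat\kappa)$ occurs.

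By (T1), there is $\tau\otimes\pi_0\le\mathrm{Jac}\,\Pi$ such that $\hat\kappa$ is a subquotient of a descent of $\pi_0$ and
$$A:=A(\tau)\subset B.\tag{3}$$
Apply (T2) to this constituent. We obtain an occurring pair $(B_1,\hat\kappa)$ in which the part of $B_1$ lying in $\frac12\mathbb Z$ is exactly $-A$. The remaining exponents of $B$ have thus been traded for exponents outside $\frac12\mathbb Z$.

Choose $\tau_1\otimes\sigma'\le\mathrm{Jac}\,\hat\kappa$ with $\sigma'$ supercuspidal. By (T3), $(B_1\sqcup e(\tau_1),\sigma')$ occurs. Apply (T1) to this pair, and then Lemma 7(b) for this $\sigma'$. With (L1), we get
$$e(\phi^-)\subset\pm A\sqcup\pm e(\tau_1)\sqcup e(\phi_{\sigma'})=\pm A\sqcup e(\phi_\kappa).\tag{4}$$

Let $n_t(C)$ be the number of entries $\ge t$ in a multiset $C$. Lemma 7(a) gives $n_t(-A)\le n_t(A)$. Let $B^0$ be obtained from $B$ by moving each segment to centre $0$. Since the centres were negative, $n_t(B)\le n_t(B^0)$. So (3) and (4) give
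$$n_t(e(\phi^-))\le2n_t(B^0)+n_t(e(\phi_\kappa))=\sum_{b\in\mathfrak p(\phi_{\hat\pi'})}n_t(e(S_b)).$$
For $k\ge1$ and $b\ge0$ we have
$$n_{(k-1)/2}(e(S_b))+n_{k/2}(e(S_b))=\max(b-k+1,0).$$
Adding the inequalities for $t=(k-1)/2$ and $t=k/2$ gives
$$R_k(\phi)=R_{k-1}(\phi^-)\le R_{k-1}(\phi_{\hat\pi'}).\qquad∎$$

## 5. Proof of Theorem A

By (W1), we must prove (1) for $\lambda\in\mathcal N(\pi)$ and $\phi=\phi_{\hat\pi}$. The case $k=0$ is trivial, and it suffices to treat maximal $\lambda$.

**Step 1: reduction to duals of discrete series.** This reduction is also in [CK] and [HLLS]. Let $I=\mathrm{St}_1\times\dots\times\mathrm{St}_r\rtimes\delta$, and let $\phi$ be the parameter formed from these data as in (L1). Suppose $\mathrm{St}_i$ is built from $\rho_i$ and a segment of length $b_i$. By (W2), each $\lambda\in\mathcal N(\hat I)$ satisfies
$$s_k(\lambda)\le s_k(\lambda_0)+2\sum_id_{\rho_i}\min(k,b_i)$$
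for some $\lambda_0\in\mathrm{WF}(\hat\delta)$. So for each fixed $k$:

$(*)$ If (1) holds for $\hat\delta$ and $\phi_\delta$, then it holds for $\phi$ and the Aubert dual of every constituent of $I$.

**Step 2: removing an odd row.** Let $\Pi$ and $\phi$ be as in Theorem C, and let $\lambda\in\mathcal N(\Pi)$ have $\lambda_1=2j+1$. By Lemmas 2 and 1(a), there is $\pi'\le D_j\Pi$ with $\lambda'=(\lambda_2,\lambda_3,\dots)\in\mathcal N(\pi')$. If (1) is known for $\pi'$ and $k-1$, then Theorem C gives
$$r_k(\lambda)=r_{k-1}(\lambda')\ge R_{k-1}(\phi_{\hat\pi'})\ge R_k(\phi).$$

**Step 3: orthogonal groups.** We use induction on $\dim V$, the case $V=0$ being trivial. By $(*)$, assume $\pi=\hat\delta$. Let $\lambda\in\mathrm{WF}(\pi)$ and $\Pi=|\cdot|^{1/4}\rtimes\pi$. The orbit induced from $\lambda$ is
$$\lambda^+=\begin{cases}(\lambda_1+2,\lambda_2,\lambda_3,\dots)&\text{if $\lambda_1$ is odd,}\\(\lambda_1+1,\lambda_2+1,\lambda_3,\dots)&\text{if $\lambda_1=\lambda_2$ is even.}\end{cases}$$
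By (W2), there is a maximal $\tilde\lambda\in\mathcal N(\Pi)$ with $\tilde\lambda\ge\lambda^+$, and $\tilde\lambda$ is itself an induced orbit of this form. So $\tilde\lambda_1$ is odd and at least $3$.

The descent in Step 2 therefore lives on a space of dimension $\dim V+2-\tilde\lambda_1<\dim V$. By induction,
$$r_k(\lambda^+)\ge r_k(\tilde\lambda)\ge R_k(\phi)\qquad(k\ge1).$$
We have $r_k(\lambda^+)=r_k(\lambda)$ unless $k=1$ and $\lambda_1=\lambda_2$ is even. In that case, convexity of $k\mapsto R_k(\phi)$ gives
$$2r_1(\lambda)=r_0(\lambda)+r_2(\lambda)\ge R_0(\phi)+R_2(\phi)\ge2R_1(\phi).$$
This proves Theorem A for orthogonal groups.

**Step 4: adding a column.**

**Lemma 8.** *Let $G(V)$ be symplectic or unitary. Let $\delta$ be a discrete series with $N$-dimensional parameter $\phi$, and let $\lambda\in\mathrm{WF}(\hat\delta)$. Let $\tilde V$ be a split quadratic, respectively skew-hermitian, space of sufficiently large even dimension, and put $l=\dim\tilde V-N$. Then there is an irreducible representation $\tilde\pi$ of $G(\tilde V)$ such that:*

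1. *its Aubert dual is a discrete series whose parameter has partition $\mathfrak p(\phi)\cup(l)$;*
2. *$\mathcal N(\tilde\pi)$ contains the partition $\tilde\lambda$ obtained by adding a column of height $\dim\tilde V-\dim V$ to $\lambda$.*

*Proof.* Let $\Theta$ be the full theta lift of $\hat\delta$, defined with unitary splitting characters. It has finite length [Ku].

Gomez and Zhu [GZ] prove that, in the stable range, generalized Whittaker models of the full lift are identified with those of the contragredient of $\hat\delta$, with orbits matched by adding a column. The contragredient has the same geometric wavefront set. So some $\tilde\pi\le\Theta$ satisfies property 2.

For property 1 we follow the argument used for tempered representations in [GS]. By Kudla's filtration ([Ku]; see [AG, §5]), $\mathrm{Jac}_\ell$ of the Weil representation, taken on the side of $\tilde V$, has pieces indexed by integers $a\le\ell$. Up to unitary characters, the piece $a$ is induced from the product of three factors:

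- the character $\nu^{(\ell-a-l)/2}$ of $\mathrm{GL}_{\ell-a}$;
- the regular representation of $\mathrm{GL}_a$;
- a smaller Weil representation.

Every central exponent of $\mathrm{Jac}_\ell\,\Theta$ appears in an irreducible quotient. So if $\tilde\tau\otimes\tilde\pi_0\le\mathrm{Jac}_\ell\,\Theta$, second adjointness gives some $a$ and some $\tau\otimes\pi_0\le\mathrm{Jac}_a\hat\delta$ with
$$\sum e(\tilde\tau)=\tfrac12(\ell-a)(\ell-a-l)+\sum e(\tau).$$
Take $\dim\tilde V>2N$, so that $\ell<l$. The first term is negative unless $a=\ell$. The second is negative unless $a=0$, by (2) and Casselman's criterion. The same criterion now shows that the Aubert dual of $\tilde\pi$ is a discrete series. Call its parameter $\tilde\phi$.

Theta lifting adds $e(S_l)$ to the exponents of the parameter. For supercuspidal representations this is contained in [AG, §4]. For all constituents of $\Theta$ it then follows from Kudla's description of cuspidal supports [Ku] and (L1). Hence $e(\tilde\phi)=e(\phi)\sqcup e(S_l)$. The exponents of a tempered parameter determine its partition, so property 1 holds. ∎

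For $k\le l$, passing from $(\hat\delta,\lambda)$ to $(\tilde\pi,\tilde\lambda)$ increases both sides of (1) by $k$. So the two inequalities are equivalent.

**Step 5: symplectic and unitary groups.** The symplectic case follows from $(*)$, Lemma 8 and Step 3.

For unitary groups we use induction on $k$, for all $V$ at once. By $(*)$, assume $\pi=\hat\delta$ and $\lambda\in\mathrm{WF}(\pi)$. If $\lambda_1$ is odd, apply Step 2 to $\pi$. If $\lambda_1$ is even, then $\tilde\lambda_1$ is odd, and we apply Step 2 to $\tilde\pi$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Let $G=G(V)$ be quasi-split. Write $\psi=\psi'\oplus\psi''$, where the Arthur $\mathrm{SL}_2$ acts through odd-dimensional representations on $\psi'$ and through even-dimensional ones on $\psi''$. This decomposition defines an endoscopic group $H'\times H''$. We use the following facts ([Ar, Theorem 2.2.1], [Mok, Theorem 3.2.1]).

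**(E1)** The stable character $S\Theta_\psi$ transfers to the twisted character of the representation $\pi_\psi$ of $\mathrm{GL}_N(E)$ attached to $\psi$.

**(E2)** The sum $\sum_{\pi\in\Pi_\psi}\Theta_\pi$, with no signs, is the transfer of $S\Theta_{\psi'}\otimes S\Theta_{\psi''}$.

For unitary groups, $\psi'$ and $\psi''$ must be twisted by characters, which changes nothing below. The use of (E2) for wavefront sets follows [LS] and [AC].

### 6.1. The upper bound

Let $\hat\psi$ be $\psi$ with its two $\mathrm{SL}_2$'s exchanged. If $\pi\in\Pi_\psi$, then $\hat\pi\in\Pi_{\hat\psi}$ ([Xu2], [AGIKMS]).

On $\mathrm{GL}_N$, the transition between irreducible and standard characters is unitriangular for Zelevinsky's order. The same holds for twisted characters, and the partition $\mathfrak p$ increases along this order. By (E1), the stable character of each of the two parts of $\hat\psi$ is therefore a combination of stable standard characters whose partitions dominate that of its Deligne $\mathrm{SL}_2$.

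Transfer takes a stable standard character to a combination of standard characters with the same parameter. So (E2) for $\hat\psi$ expresses the sum of the members of $\Pi_{\hat\psi}$ through standard modules whose parameters $\phi$ satisfy $\mathfrak p(\phi)\ge\mathfrak p(\psi)$. Hence $\hat\pi$ is a constituent of one of them. By $(*)$ and Theorem A, every orbit in $\mathrm{WF}(\pi)$ is $\le d(\mathfrak p(\phi))\le d(\mathfrak p(\psi))$.

### 6.2. Sharpness

For a nilpotent orbit $\mathcal O$ of a reductive group $H$, put
$$\beta(\mathcal O)=\tfrac12(\dim H-\operatorname{rank}H-\dim\mathcal O).$$
Let $D$ be the Weyl discriminant. The functions $|D|^{1/2}\hat\mu_{\mathcal O}$ are linearly independent, locally bounded, and locally constant on the regular set [HC]. Replacing $X$ by $t^2X$ multiplies $|D|^{1/2}\hat\mu_{\mathcal O}$ by $|t|^{2\beta(\mathcal O)}$.

Call the least $\beta(\mathcal O)$ occurring in the expansion of a virtual character its *order*. By §6.1, it suffices to show that $\sum_{\pi\in\Pi_\psi}\Theta_\pi$ has order at most $\beta(d(\mathfrak p(\psi)))$.

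Put $\mu'=\mathfrak p(\psi')^t$, $\mu''=\mathfrak p(\psi'')^t$ and $\mu=\mu'+\mu''=\mathfrak p(\psi)^t$. Then
$$\mu'=(c_0,c_1,c_1,c_2,c_2,\dots),\qquad\mu''=(d_1,d_1,d_2,d_2,\dots).\tag{5}$$
Let $\theta$ be the standard pinned involution of the general linear group in (E1). Its fixed group is unitary if $E\ne F$. If $E=F$, it is symplectic or odd orthogonal, according as the dimension is even or odd. By (5), $\mu'$ and $\mu''$ are Jordan types for the respective fixed groups. We compute $\beta(\mu')$ and $\beta(\mu'')$ in those groups.

**Lemma 9.** *$S\Theta_{\psi'}$ has order at most $\beta(\mu')$, and $S\Theta_{\psi''}$ has order at most $\beta(\mu'')$.*

*Proof.* We adapt the method of [MW1] and [Kon] so that it covers $p=2$. We treat $\psi'$; for $\psi''$ take $c_0=0$.

Choose $t\in E^\times$ such that $x\mapsto\psi_F(\mathrm{tr}_{E/F}\,tx)$ has conductor $\mathfrak o_E$. Write the form defining $\theta$ as the sum of a $c_0$-dimensional space and a hyperbolic space $Y\oplus Y^*$. Let $f\in\mathfrak{gl}^\theta$ be regular nilpotent on the first summand and of type $(c_1,c_2,\dots)$ on $Y$ and $Y^*$. Then $f$ has type $\mu'$.

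The operator $t^{-1}f$ has a Jordan basis whose Gram matrix is monomial, with nonzero entries of equal valuation. Let $\Lambda$ be the lattice it spans. Then $\mathfrak A=\mathrm{End}(\Lambda)$ is $\theta$-stable. With $\varpi$ a uniformizer of $F$, put
$$K_n=1+\varpi^n\mathfrak A,\qquad\xi_n(1+Z)=\psi_F\big(\varpi^{-2n}\,\mathrm{tr}_{E/F}\mathrm{tr}(fZ)\big).$$
This is a $\theta$-invariant character of $K_n$.

Near $1$, the character of $\pi_{\psi'}$ is that of $\mathrm{Ind}_P1$, where $P$ has block sizes $\mathfrak p(\psi')$, plus a combination of characters $\mathrm{Ind}_Q1$ with smaller Richardson orbits ([Ho], [MW1, II.2]). By Mackey theory, the multiplicity of $\xi_n$ in $\mathrm{Ind}_Q1$ is the number of flags $(\Lambda_i)$ of type $Q$ in $\Lambda/\varpi^n\Lambda$ with $t^{-1}f\Lambda_i\subset\Lambda_{i-1}$. For $P$ the only such flag is the flag of kernels. For the other $Q$ there is none.

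So for large $n$ the $\xi_n$-eigenspace of $\pi_{\psi'}$ is a line, and $\theta$ has nonzero trace on it. In terms of the twisted character $\tilde\Theta$,
$$\int_{K_n}\tilde\Theta(g\theta)\,\overline{\xi_n(g)}\,dg\ne0.$$

Use the local coordinates $g\theta=\exp(W)\exp(Z)\,\theta\exp(-W)$, with $\theta W=-W$ and $\theta Z=Z$. Their Jacobian has constant absolute value near $0$. By [Cl], $\tilde\Theta(\exp(Z)\theta)=\hat T(Z)$ near $0$, where $T$ is a combination of nilpotent orbital integrals on $\mathfrak{gl}^\theta$. Integrating over $W$ turns the integral into $\hat T(\varphi_n)=T(\hat\varphi_n)$, for a function $\varphi_n$ of $Z$.

There is a constant $c$ such that adding $Z_1\in\varpi^{n+c}\mathfrak A^\theta$ to $Z$ changes $g\in K_n$ to $g+Z_1$ modulo $\varpi^{2n}\mathfrak A$. Hence
$$\varphi_n(Z+Z_1)=\overline{\xi_n(1+Z_1)}\,\varphi_n(Z).$$
So $\hat\varphi_n$ is supported in $\varpi^{-2n}(f+\varpi^{n-c'}\mathfrak A)$ for a constant $c'$. The support of $T$ is closed and stable under scaling by squares. Letting $n\to\infty$, we see that it contains $f$. Thus $T$ involves an orbit with $\beta\le\beta(\mu')$.

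By (E1), $|D(Z)|^{1/2}\hat T(Z)$ is a finite sum, with bounded coefficients, of values of $|D|^{1/2}S\Theta_{\psi'}$ at elements with the same nontrivial eigenvalues as $\exp(2Z)$. Comparing decay as $Z$ is scaled to $0$ proves the lemma. ∎

**Lemma 10.** *The order of $\sum_{\pi\in\Pi_\psi}\Theta_\pi$ is the sum of the orders of $S\Theta_{\psi'}$ and $S\Theta_{\psi''}$.*

*Proof.* Let $\Phi'$ and $\Phi''$ be the homogeneous terms of lowest order in $|D|^{1/2}S\Theta_{\psi'}$ and $|D|^{1/2}S\Theta_{\psi''}$. Near the identity, the transfer factor agrees with the Lie algebra transfer factor. The latter, without its discriminant term, is invariant under scaling by squares. By (E2), it suffices to show that the transfer of $\Phi'\otimes\Phi''$ is nonzero.

Encode a generic stable class by the set of irreducible factors of its characteristic polynomial. If $E=F$, discard a zero eigenvalue and regard the polynomial as a polynomial in the square of the variable. If $E\ne F$, rescale the variable so that the coefficients lie in $F$. Extending by zero, we regard $\Phi'$ and $\Phi''$ as functions on finite sets of irreducible polynomials.

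The transfer factor is constant on a Kostant section [Kot]. On that section the transfer is therefore a nonzero multiple of
$$\Phi(X)=\sum_{X=X'\sqcup X''}\Phi'(X')\,\Phi''(X'').$$

Choose sets $X'_0$ and $X''_0$ at which $\Phi'$ and $\Phi''$, respectively, are nonzero. For each $z\in X_0'\cup X_0''$, choose a nonprincipal ultrafilter $\mathcal U_z$ on irreducible polynomials that converges to $z$. For a locally bounded function $\Psi$, define a function on words in these letters by
$$\tilde\Psi(z_1\cdots z_m)=\lim_{x_1\to\mathcal U_{z_1}}\cdots\lim_{x_m\to\mathcal U_{z_m}}\Psi(\{x_1,\dots,x_m\}).$$
Then $\tilde\Phi$ is the shuffle product of $\tilde\Phi'$ and $\tilde\Phi''$. Both factors have finite support, and both are nonzero by local constancy at $X_0'$ and $X_0''$. The shuffle algebra over $\mathbb C$ is a polynomial ring [Ra], hence a domain. So $\Phi\ne0$. ∎

**Lemma 11.** $\beta(\mu')+\beta(\mu'')\le\beta(d(\mathfrak p(\psi)))$.

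*Proof.* For unitary groups, $d(\mathfrak p(\psi))=\mu$ and $\beta(\lambda)=\sum_{k\ge1}r_k(\lambda)$, so equality holds.

In types $B_n$, $C_n$, $D_n$, put $\eta=-1,0,1$ respectively. Let $\bar k\in\{0,1\}$ be the parity of $k$. The usual formula for the dimension of an orbit can be written
$$\beta(\lambda)=\sum_{k\ge1}\big(n-u_k(\lambda)\big),\qquad u_k(\lambda)=\Big\lfloor\frac{s_k(\lambda)+\eta\bar k}2\Big\rfloor.$$

By (5), $s_k(\mu')\equiv\dim\psi'\pmod 2$ for odd $k$, and $s_k(\mu'')$ is even for even $k$. Also, $\mu''$ has only even parts if the dual group is orthogonal, and $\mu'$ has only even parts if it is symplectic. Hence
$$u_k(\mu')+u_k(\mu'')=\lfloor s_k(\mu')/2\rfloor+\lfloor s_k(\mu'')/2\rfloor=\lfloor s_k(\mu)/2\rfloor.$$

The same parity facts show that $s_k(\mu)$ is even when $G$ has type $B$ and $k$ is even, and when $G$ has type $D$ and $k$ is odd. Together with $s_k(d(\mathfrak p(\psi)))\le s_k(\mu)+\varepsilon$, this gives
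$$u_k(d(\mathfrak p(\psi)))\le\lfloor s_k(\mu)/2\rfloor$$
in all three types. The ranks of the two fixed groups add up to $n$, so summing over $k$ proves the lemma. ∎

By Lemmas 9–11, the expansion of some $\pi\in\Pi_\psi$ contains an orbit of dimension at least $\dim d(\mathfrak p(\psi))$. By §6.1 this orbit is $d(\mathfrak p(\psi))$, and it dominates every other orbit in the expansion of $\pi$. So $\mathrm{WF}(\pi)=\{d(\mathfrak p(\psi))\}$, which proves Theorem B. ∎

## References

- [AIMV] J. Adams, A. Ionov, L. Mason-Brown, D. Vogan, *The unitarity of Arthur packets for real reductive groups*, arXiv:2606.01609.
- [AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, *Multiplicity one theorems*, Ann. of Math. 172 (2010).
- [Ar] J. Arthur, *The endoscopic classification of representations*, AMS, 2013.
- [AC] H. Atobe, D. Ciubotaru, *Endoscopic transfer and the wavefront upper bound conjecture*, arXiv:2602.22504.
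- [AG] H. Atobe, W. T. Gan, *Local theta correspondence of tempered representations and Langlands parameters*, Invent. Math. 210 (2017).
- [AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.
- [Au] A.-M. Aubert, *Dualité dans le groupe de Grothendieck de la catégorie des représentations lisses de longueur finie d'un groupe réductif p-adique*, Trans. AMS 347 (1995).
- [BD] J. Bernstein (written by P. Deligne), *Le « centre » de Bernstein*, Hermann, 1984.
- [BZ] I. Bernstein, A. Zelevinsky, *Induced representations of reductive p-adic groups I*, Ann. Sci. ÉNS 10 (1977).
- [CK] D. Ciubotaru, J.-L. Kim, *The wavefront set: bounds for the Langlands parameter*, Math. Ann. 393 (2025).
- [CMO] D. Ciubotaru, L. Mason-Brown, E. Okada, *Wavefront sets of unipotent representations of reductive p-adic groups II*, arXiv:2303.10713.
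- [Cl] L. Clozel, *Characters of non-connected, reductive p-adic groups*, Canad. J. Math. 39 (1987).
- [GGP1] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical L-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).
- [GGP2] W. T. Gan, B. Gross, D. Prasad, *Branching laws for classical groups: the non-tempered case*, Compos. Math. 156 (2020).
- [GI] W. T. Gan, A. Ichino, *The Gross–Prasad conjecture and local theta correspondence*, Invent. Math. 206 (2016).
- [GS] W. T. Gan, G. Savin, *Representations of metaplectic groups I*, Compos. Math. 148 (2012).
- [GRS] D. Ginzburg, S. Rallis, D. Soudry, *The descent map from automorphic representations of GL(n) to classical groups*, World Scientific, 2011.
- [GGS] R. Gomez, D. Gourevitch, S. Sahi, *Generalized and degenerate Whittaker models*, Compos. Math. 153 (2017).
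- [GZ] R. Gomez, C.-B. Zhu, *Local theta lifting of generalized Whittaker models associated to nilpotent orbits*, GAFA 24 (2014).
- [HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.
- [HC] Harish-Chandra, *Admissible invariant distributions on reductive p-adic groups*, AMS, 1999.
- [HLLS] A. Hazeltine, B. Liu, C.-H. Lo, F. Shahidi, *On the upper bound of wavefront sets of representations of p-adic groups*, arXiv:2403.11976.
- [Ho] R. Howe, *The Fourier transform and germs of characters*, Math. Ann. 208 (1974).
- [Ji] D. Jiang, *Automorphic integral transforms for classical groups I*, Contemp. Math. 614 (2014).
- [JLZ] D. Jiang, D. Liu, L. Zhang, *Arithmetic wavefront sets and generic L-packets*, arXiv:2207.04700.
- [Kon] T. Konno, *Twisted endoscopy and the generic packet conjecture*, Israel J. Math. 129 (2002).
- [Kot] R. Kottwitz, *Transfer factors for Lie algebras*, Represent. Theory 3 (1999).
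- [Ku] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986).
- [LS] B. Liu, F. Shahidi, *On Jiang's wavefront sets conjecture for representations in local Arthur packets*, arXiv:2603.13465.
- [Lo] C.-H. Lo, *On the generic case of Jiang's conjecture*, arXiv:2610.41765.
- [Mœ] C. Mœglin, *Paquets stables des séries discrètes accessibles par endoscopie tordue; leur paramètre de Langlands*, Contemp. Math. 614 (2014).
- [MR] C. Mœglin, D. Renard, *Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-déployés*, Lecture Notes in Math. 2221 (2018).
- [MT] C. Mœglin, M. Tadić, *Construction of discrete series for classical p-adic groups*, J. AMS 15 (2002).
- [MW1] C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes p-adiques*, Math. Z. 196 (1987).
- [MW2] C. Mœglin, J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les groupes spéciaux orthogonaux: le cas général*, Astérisque 347 (2012).
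- [Mok] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. AMS 235 (2015).
- [Ra] D. Radford, *A natural ring basis for the shuffle algebra and an application to group schemes*, J. Algebra 58 (1979).
- [Ta] M. Tadić, *Structure arising from induction and Jacquet modules of representations of classical p-adic groups*, J. Algebra 177 (1995).
- [Va] S. Varma, *On a result of Moeglin and Waldspurger in residual characteristic 2*, Math. Z. 277 (2014).
- [Wa1] J.-L. Waldspurger, *Une variante d'un résultat de Aizenbud, Gourevitch, Rallis et Schiffmann*, Astérisque 346 (2012).
- [Wa2] J.-L. Waldspurger, *Représentations de réduction unipotente pour SO(2n+1), III*, Algebra Number Theory 12 (2018).
- [Xu1] B. Xu, *On the cuspidal support of discrete series for p-adic quasisplit Sp(N) and SO(N)*, arXiv:1504.08364.
- [Xu2] B. Xu, *On Mœglin's parametrization of Arthur packets for p-adic quasisplit Sp(N) and SO(N)*, Canad. J. Math. 69 (2017).
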